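\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\area}{\operatorname{Area}}
\newcommand{\interior}{\operatorname{int}}
\newcommand{\F}{\mathcal F}
\newcommand{\Hy}{\mathcal H}
\newcommand{\Z}{\mathbb Z}

\begin{document}
\title[Collapsing with a scalar curvature bound]{Perelman's collapsing theorem for $3$-manifolds with a scalar curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the lower bound on sectional curvature in Perelman's collapsing theorem can be replaced by a lower bound on scalar curvature. In fact an integral bound with the critical exponent is enough. If every point of a closed oriented $3$-manifold is the center of a sufficiently collapsed ball, of any radius, on which $\int (R_-/6)^{3/2}\le\Lambda$, and if $\Lambda$ is less than the volume $0.9427\ldots$ of the Weeks manifold, then the manifold is a graph-manifold. This constant is sharp. For an arbitrary closed oriented $3$-manifold, the optimal $\Lambda$ tends under collapse to the largest volume of a hyperbolic piece. The collapsing theorem also holds with mean convex toral boundary.
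\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Perelman's collapsing theorem \cite[Theorem 7.4]{P}, in the form proved by Cao and Ge \cite{CaG}, says that a compact oriented $3$-manifold is a graph-manifold if it is locally volume collapsed at scales where its sectional curvature is bounded below. In this paper we prove that only the scalar curvature matters.

\subsection{Statement of the results and the obstacles to their proof}

Throughout, $M$ is a compact connected oriented Riemannian $3$-manifold which is closed or has mean convex toral boundary. We write $R$ for the scalar curvature and $R_-=\max\{-R,0\}$. As in \cite{CaG}, a \emph{graph-manifold} is a connected sum of solid tori and of manifolds that split along incompressible tori into Seifert pieces. By geometrization, this means that the geometric decomposition has no hyperbolic piece. For a hyperbolic piece $N$, we write $\vol(N)$ for the volume of its complete hyperbolic metric.

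\begin{theorem}[\textbf{Collapsing with a scalar curvature bound}]\label{A}
There is a universal $\omega_0>0$ with the following property. Suppose that for each $x\in M$ there is a radius $\rho=\rho(x)>0$ such that
\[
\vol B(x,\rho)\le\omega_0\rho^3\qquad\text{and}\qquad R\ge-6\rho^{-2}\ \text{ on }B(x,\rho).
\]
Then $M$ is a graph-manifold.
\end{theorem}

This contains the main theorem of \cite{CaG}, since $\sec\ge-\rho^{-2}$ implies $R\ge-6\rho^{-2}$. No regularity of $\rho(x)$ is assumed. The hypotheses of \cite{CaG} on the diameter, on the collars and on incompressibility of the boundary are not needed.

Theorem \ref{A} is the case $\Lambda=\omega$ of our main result. We say that $M$ is \emph{$(\Lambda,\omega)$-collapsed} if for each $x\in M$ there is a radius $\rho>0$ with
\begin{equation}\label{hyp}
\vol B(x,\rho)\le\omega\rho^3\qquad\text{and}\qquad\int_{B(x,\rho)}(R_-/6)^{3/2}\le\Lambda .
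\end{equation}
The least volume of an orientable hyperbolic $3$-manifold is the volume $v_W=0.9427\ldots$ of the Weeks manifold \cite{GMM}.

\begin{theorem}[\textbf{Sharp integral version}]\label{B}
There are universal constants $c,C>0$ such that if $M$ is $(\Lambda,\omega)$-collapsed and $(\Lambda+\omega)^2\omega\le c$, then every hyperbolic piece $N$ of $M$ satisfies
\[
\vol(N)^{2/3}\le\Lambda^{2/3}+C\omega^{2/3}.
\]
In particular, for each $\Lambda<v_W$ there is an $\omega>0$ such that every $(\Lambda,\omega)$-collapsed $M$ is a graph-manifold.
\end{theorem}

The Weeks manifold is $(v_W,\omega)$-collapsed for every $\omega>0$, as one sees by taking $\rho$ large. So $v_W$ cannot be increased. The bound is in fact asymptotically sharp on every closed manifold.

\begin{theorem}\label{C}
Let $M$ be closed, and let $\Lambda_M(\omega)$ be the infimum of those $\Lambda$ for which $M$ has a $(\Lambda,\omega)$-collapsed metric. Then $\lim_{\omega\to0}\Lambda_M(\omega)$ is the largest volume of a hyperbolic piece of $M$, and is $0$ if there is none.
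\end{theorem}

Section \ref{sharp} shows that the exponent $3/2$ cannot be lowered and that the restriction on $\Lambda^2\omega$ cannot be dropped. We also obtain a lower bound for volumes of balls of every radius.

\begin{cor}\label{D}
There are universal $c',C>0$ such that if $R\ge-6$ and $M$ has a hyperbolic piece $N$, then for all $r>0$
\[
\sup_{x\in M}\vol B(x,r)\ge\min\Big\{c'r^3,\ c'r,\ \frac{\vol(N)}{(1+Cr^{-2})^{3/2}}\Big\}.
\]
\end{cor}

The known proofs of the collapsing theorem pass to Gromov--Hausdorff limits or to local models of non-negative curvature. A scalar curvature bound provides neither. It also gives no volume comparison, so the radii $\rho(x)$ at nearby points need not be comparable.

\subsection{Earlier work}

Under a sectional curvature bound, versions of the collapsing theorem were proved by Shioya--Yamaguchi \cite{ShY}, Morgan--Tian \cite{MT}, Bessi\`eres--Besson--Boileau--Maillot--Porti \cite{BBBMP}, Cao--Ge \cite{CaG} and Kleiner--Lott \cite{KL}. Under a Ricci curvature bound there is Gromov's isolation theorem \cite{G82}: if $\operatorname{Ric}\ge-2$ and all unit balls of a closed $3$-manifold have small volume, then its simplicial volume vanishes. By geometrization it is then a graph-manifold.

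For scalar curvature, the closest result is the following global inequality. Here $\|X\|$ is the simplicial volume and $v_3$ is the volume of the regular ideal tetrahedron, so that $v_3\|X\|$ is the total volume of the hyperbolic pieces of $X$ \cite{So}.

\begin{theorem}[Perelman \cite{P}; see {\cite[Theorem 3.1]{AST}}]\label{Per}
If $X$ is a closed oriented Riemannian $3$-manifold with $R\ge-6$, then $\vol(X)\ge v_3\|X\|$.
\end{theorem}

Agol, Storm and Thurston \cite{AST} extended this to manifolds with minimal boundary. Gromov's conjectured inequality $\|X\|\le C_n\int_XR_-^{n/2}$ in all dimensions is the subject of the recent preprint \cite{OA}. These inequalities force $\|X\|=0$ in dimension $3$ when the \emph{total} volume or curvature integral is small. Both totals can be arbitrarily large under \eqref{hyp}.

Our proof uses geometrization and Theorem \ref{Per}. It therefore rests on the classical collapsing theorem and is not a new proof of it. We do not know whether $\omega$ in the last sentence of Theorem \ref{B} can be chosen independently of $\Lambda<v_W$.

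\subsection{Outline of the proof}

We remove collapsed balls from $M$ one at a time, largest first. After each removal we double the remainder along its new boundary. The $k$-th manifold is thus closed and carries an action of $(\Z/2)^k$, and all volumes are divided by $2^k$. Three facts are needed.

\begin{enumerate}
\item A suitable cut, followed by doubling, preserves a spectral lower bound for $R$, up to a loss of order $\rho^{-2}$ near the cut (Section \ref{cut}).
\item A collapsed band contains a separating union of spheres and tori (Section \ref{tori}).
\item Given such a union, a hyperbolic piece survives, with no loss of volume, in the double of one of the two sides (Section \ref{top}).
\end{enumerate}

By Theorem \ref{Per}, a piece that is too large cannot survive on the side of the ball. So it survives in the remainder at every step. This is absurd, because the remainder is eventually empty. A choice of good balls keeps the losses in (1) summable (Section \ref{proof}).

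Several tools are borrowed. The smoothing of doubles follows \cite{Mi,AST}, and repeated reflection was used for scalar curvature by Gromov \cite{G14}. The cuts are weighted $\mu$-bubbles \cite{G23,Zh,CL}. Section \ref{tori} combines an interior estimate of Keller--Osserman type with the stability argument of Schoen--Yau \cite{SY}. Good balls are due to Gromov \cite{G83}; see also Guth \cite{Gu}.

\section{Potentials, doubles and soap bubbles}\label{cut}

Manifolds other than $M$ are compact and $3$-dimensional, but may be disconnected or empty. The mean curvature $H$ of a boundary is taken with respect to the outer normal $\nu$, and is positive for a Euclidean ball. We use Perelman's quadratic form with a boundary term,
\[
\F_X(v)=\int_X\big(4|\nabla v|^2+Rv^2\big)+2\int_{\partial X}Hv^2 .
\]

\begin{definition}
A continuous function $F\ge0$ is a \emph{potential} for $X$ if $\F_X(v)+\int_XFv^2>0$ for all non-zero $v\in H^1(X)$.
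\end{definition}

The first eigenvalue of this form is then positive. By the trace inequality, the form is at least $\kappa\|v\|_{H^1}^2$ for some $\kappa=\kappa(X,F)>0$. For example, $R_-+\eta$ is a potential for $M$ for every $\eta>0$.

\begin{lemma}\label{volume}
If $X$ is closed and oriented and has a potential $F$, then $v_3\|X\|\le\int_X(F/6)^{3/2}$.
\end{lemma}
\begin{proof}
We may assume that $X$ is connected and $\|X\|>0$. By Theorem \ref{Per} and scaling, $X$ has no metric with $R\ge0$. So the solution of the Yamabe problem gives $u>0$ with $-8\Delta u+Ru=-6u^5$. Then
\[
6\int u^6=-\int\big(8|\nabla u|^2+Ru^2\big)\le\int Fu^2\le\|F\|_{3/2}\Big(\int u^6\Big)^{1/3}.
\]
Hence $\int u^6\le\int(F/6)^{3/2}$. Apply Theorem \ref{Per} to $u^4g$.
\end{proof}

\subsection{Doubling}

Let $DU$ be the double of $U$ and $\pi:DU\to U$ the folding map. If $U$ is closed, $DU$ consists of two copies of $U$. If $U$ is oriented, we orient $DU$ so that $\pi$ preserves orientation on the first copy.

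\begin{lemma}\label{double}
Let a finite group $G$ act isometrically on $U$, let $F$ be a potential for $U$, and let $\eta>0$. Then $DU$ has a smooth $G\times\Z/2$-invariant metric for which $F\circ\pi$ is a potential, $|d\pi|\le1+\eta$, and $\pi_*\vol_{DU}\le2(1+\eta)\vol_U$.
\end{lemma}
\begin{proof}
Near $\partial U$ write $g=dt^2+g_t$, where $t$ is the distance to $\partial U$. Then $\operatorname{tr}(g_0^{-1}\dot g_0)=-2H$. Use the signed coordinate $t$ on $DU$. Fix a smooth even convex function $\sigma$ with $\sigma(t)=|t|$ for $|t|\ge1$, and put $\sigma_\delta(t)=\delta\sigma(t/\delta)$. The metrics $g^\delta=dt^2+g_{\sigma_\delta(t)}$ are smooth and invariant. They equal $\pi^*g$ outside the strip $\{|t|\le\delta\}$ and converge to it uniformly as $\delta\to0$.

The scalar curvature of a metric $dt^2+\gamma_t$ is $R(\gamma_t)-\operatorname{tr}(\gamma_t^{-1}\ddot\gamma_t)$ plus terms quadratic in $\dot\gamma_t$. Since $\sigma_\delta=O(\delta)$, $|\sigma_\delta'|\le1$ and $\sigma_\delta''=O(1/\delta)$ on the strip, we have there
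\[
R(g^\delta)=2\sigma_\delta''(t)H+O(1),\qquad \sigma_\delta''\ge0,\qquad\int\sigma_\delta''\,dt=2 .
\]
Let $v\in H^1(DU)$ have restrictions $v_1,v_2$ to the two copies of $U$. The integral of $R(g^\delta)v^2$ over the strip differs from $4\int_{\partial U}Hv^2$ by at most a constant times $\int_{|t|\le\delta}(v^2+|v||\nabla v|)$. Moreover $\int_{|t|\le\delta}v^2=O(\delta)\|v\|^2_{H^1}$. Therefore
\[
\F_{(DU,g^\delta)}(v)+\int(F\circ\pi)v^2\ge\sum_{i=1}^2\Big(\F_U(v_i)+\int_UFv_i^2\Big)-o(1)\|v\|_{H^1}^2,
\]
uniformly in $v$. The sum is at least $\kappa\|v\|_{H^1}^2$, so a small $\delta$ will do.
\end{proof}

\subsection{Cutting}

The following setting is used here and in Section \ref{tori}.

\smallskip
\noindent(S) \emph{$X$ is closed, $G$ is a finite group of isometries of $X$, and $F$ is an invariant potential. The function $f$ is invariant and Lipschitz with $|\nabla f|\le2$. Finally, $a<b$ and $\ell=b-a$.}
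\smallskip

Mollifying and averaging over $G$ gives a smooth invariant $f_1$ with $|f_1-f|<\ell/8$ and $|\nabla f_1|\le3$. Choose regular values $a_1\in(a+\ell/8,a+\ell/4)$ and $b_1\in(b-\ell/4,b-\ell/8)$. Then $\ell_1=b_1-a_1\ge\ell/2$, and the smooth band $A=\{a_1\le f_1\le b_1\}$ lies in $\{a<f<b\}$.

\begin{prop}\label{bubble}
Assume {\rm(S)} and put $C_1=(12\pi)^2$. There is an invariant compact domain $U$ with smooth boundary, with $\{f\le a\}\subset\interior U$ and $U\subset\{f<b\}$, that has the following property. If $F''\ge0$ is continuous and $F''\ge C_1\ell^{-2}$ on $\{a\le f\le b\}$, then $F+F''$ is a potential for $U$.
\end{prop}
\begin{proof}
Choose a smooth invariant $F'\le F$ so close to $F$ that $-4\Delta+R+F'$ is still positive. On each component of $X$ let $u>0$ be its $L^2$-normalized first eigenfunction, with eigenvalue $\lambda>0$. Then $w=u^2$ is invariant. Put
\[
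m=\frac{a_1+b_1}2,\qquad K=\frac{6\pi}{\ell_1},\qquad h=-K\tan\frac{\pi(f_1-m)}{\ell_1}\quad\text{on }\interior A .
\]
Then $2|\nabla h|\le K^2+h^2$ and $K^2\le C_1\ell^{-2}$. Let $U_0=\{f_1\le m\}$ and minimize
\[
\int_{\partial^*U}w-\int(1_U-1_{U_0})\,hw
\]
over sets of finite perimeter with $U\triangle U_0\Subset\interior A$. Since $h\to\pm\infty$ at the two ends of $A$, thin collars of $\partial A$ are barriers. Thus minimizers exist, their boundaries are smooth and lie in a fixed compact subset of $\interior A$, and they satisfy
\begin{equation}\label{EL}
H+\partial_\nu\log w=h;
\end{equation}
see \cite[\S3]{CL}. The union of two minimizers is a minimizer, by submodularity of the perimeter. So a minimizer of largest volume contains all others and is invariant. Call it $U$.

Let $\Psi\ge0$ be a Lipschitz function on $U$ that vanishes on $U\cap U_0$. Comparing $U$ with $U\setminus\{\Psi>t\}$ gives, for almost every $t>0$,
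\[
\int_{\partial U\cap\{\Psi>t\}}w\le\int_{\{\Psi=t\}}w+\int_{\{\Psi>t\}}hw .
\]
Integrating in $t$ yields
\begin{equation}\label{trace}
\int_{\partial U}\Psi w\le\int_U\big(|\nabla\Psi|+h\Psi\big)w .
\end{equation}

Now let $v=u\varphi$ with $\varphi$ smooth on $U$. Integration by parts and \eqref{EL} give
\[
\F_U(v)+\int_UF'v^2=\int_U\big(4|\nabla\varphi|^2+\lambda\varphi^2\big)w+2\int_{\partial U}h\varphi^2w .
\]
Let $U'=U\setminus U_0$, where $h<0$. Apply \eqref{trace} with $\Psi=|h|\varphi^2$ on $U'$ and $\Psi=0$ elsewhere. The right side above is then at least
\begin{align*}
\int_U\lambda v^2&+\int_{U'}\Big(4|\nabla\varphi|^2-4|h||\varphi||\nabla\varphi|+2h^2\varphi^2-2|\nabla h|\varphi^2\Big)w\\
&\ge\int_U\lambda v^2+\int_{U'}\big(h^2-2|\nabla h|\big)v^2\ \ge\ \int_U\lambda v^2-K^2\int_{U'}v^2 .
\end{align*}
Since $U'\subset A$, the proposition follows.
\end{proof}

\section{Spheres and tori in collapsed bands}\label{tori}

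Proposition \ref{bubble} gives no control on the genus of $\partial U$. We now find a second surface, whose genus we do control.

A \emph{toral domain} in an oriented manifold $Y$ is a compact $3$-dimensional submanifold of $\interior Y$ whose boundary consists of spheres and tori. An isometric action of $G$ is \emph{admissible} if $G\cong(\Z/2)^k$ for some $k\ge0$ and no non-trivial element fixes a non-empty open set pointwise. Admissibility passes from $(U,G)$ to $(DU,G\times\Z/2)$.

\begin{prop}\label{toral}
There is a universal $c_1>0$ with the following property. Assume {\rm(S)}, with $X$ oriented and the action admissible. Put
\[
\mu=\frac1{|G|}\int_{\{a<f<b\}}F^{3/2},\qquad\theta=\frac{\vol\{a<f<b\}}{|G|\,\ell^3}.
\]
If $(\mu+\theta)^2\theta\le c_1$, then there is a toral domain $\Omega$ with $\{f\le a\}\subset\Omega\subset\{f<b\}$.
\end{prop}
\begin{proof}
Discard the closed components of the band $A$.

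\smallskip\noindent{\bf Step 1.} \emph{A conformal metric with mean convex boundary.} Take $\beta$ so large that $H+\beta/2>0$ on $\partial A$ and $\beta\area(\partial A')>\int_{A'}R$ for each component $A'$ of $A$. Minimize
\[
\int_A\Big(8|\nabla u|^2+Ru^2+\tfrac13u^6\Big)-\beta\int_{\partial A}u^2
\]
over invariant $u\in H^1(A)$. This functional is coercive and weakly lower semicontinuous. On each component it is negative on small positive constants. So it has a minimizer $u\ge0$ that vanishes identically on no component, and
\begin{equation}\label{yam}
-8\Delta u+Ru=-u^5\ \text{ in }A,\qquad8\partial_\nu u=\beta u\ \text{ on }\partial A .
\end{equation}
As $u$ is a subsolution of a linear Robin problem, it is bounded, hence smooth. It is positive by the maximum principle and Hopf's lemma. The invariant metric $\tilde g=u^4g$ has scalar curvature $-1$ and boundary mean curvature $u^{-2}(H+\beta/2)>0$.

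\smallskip\noindent{\bf Step 2.} \emph{A level set of small area.} Let $A_0$ be the part of $A$ on which $f_1$ lies in the middle third of $[a_1,b_1]$. Choose a Lipschitz function $0\le\psi\le1$ with $\psi=1$ on $A_0$, $\psi=0$ on $\partial A$ and $|\nabla\psi|\le18/\ell$. Put $\varphi=\psi^{3/2}$. Multiplying \eqref{yam} by $u\varphi^2$ gives
\[
\int_Au^6\varphi^2=8\int_Au^2|\nabla\varphi|^2-\int_A\big(8|\nabla(u\varphi)|^2+R(u\varphi)^2\big).
\]
Extend $u\varphi$ by zero to $X$. Since $F$ is a potential,
\[
\int_Au^6\psi^3\le\int_Au^2\psi\,\big(F+18|\nabla\psi|^2\big).
\]
H\"older's inequality now gives $\int_{A_0}u^6\le\int_A(F+18|\nabla\psi|^2)^{3/2}\le C'|G|(\mu+\theta)$. Here and below, $C'$ denotes universal constants. By the coarea formula, some regular level set of $f_1$ in $A_0$ has $\tilde g$-area at most
\begin{equation}\label{small}
\frac{18}{\ell}\int_{A_0}u^4\le\frac{18}{\ell}\Big(\int_{A_0}u^6\Big)^{2/3}\vol(A)^{1/3}\le C'|G|(\mu+\theta)^{2/3}\theta^{1/3}.
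\end{equation}
We choose $c_1$ so that this is less than $\pi|G|/2$.

\smallskip\noindent{\bf Step 3.} \emph{A least area surface.} Minimize the $\tilde g$-perimeter in $\interior A$ among subsets of $A$ that contain a neighborhood of $\{f_1=a_1\}$ and miss a neighborhood of $\{f_1=b_1\}$. The strictly mean convex boundary is a barrier, so minimizers exist and are bounded by smooth minimal surfaces in $\interior A$. As before, the largest minimizer $E$ is invariant. Let $\Omega=\{f_1\le a_1\}\cup E$. By \eqref{small}, $\partial\Omega$ has $\tilde g$-area less than $\pi|G|/2$.

Let $\Sigma$ be a component of $\partial\Omega$, with stabilizer $G_\Sigma$. It has $|G|/|G_\Sigma|$ translates, so $\area_{\tilde g}\Sigma<\pi|G_\Sigma|/2$. It is two-sided and stable. The stability inequality with test function $1$ and the Gauss equation give $4\pi\chi(\Sigma)\ge-\area_{\tilde g}\Sigma$. Thus
\[
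\chi(\Sigma)/|G_\Sigma|>-1/8 .
\]
On the other hand, the stabilizer of a point of $X$ is an elementary abelian $2$-group that embeds in $O(3)$. Its order therefore divides $8$. Counting orbits of simplices in an invariant triangulation of $\Sigma$ shows that $\chi(\Sigma)/|G_\Sigma|\in\frac18\Z$. Hence $\chi(\Sigma)\ge0$. Being orientable, $\Sigma$ is a sphere or a torus.
\end{proof}

\section{Hyperbolic pieces under cutting and doubling}\label{top}

This section is topological, and all manifolds are oriented. The tori of Proposition \ref{toral} may be compressible, and the manifolds may be reducible. We use bounded cohomology to keep track of hyperbolic pieces in this situation.

\subsection{The class of a toral domain}

Let $\Omega$ be a toral domain in $Y$, with relative fundamental cycle $z$. The bounded cohomology of $\partial\Omega$ vanishes in positive degrees. So for a bounded $3$-cocycle $\alpha$ on $Y$ there is a bounded cochain $\gamma$ on $\partial\Omega$ with $\delta\gamma=\alpha|_{\partial\Omega}$. The number $\alpha(z)-\gamma(\partial z)$ depends only on the class of $\alpha$. This defines a linear functional $[\Omega]=[\Omega]_Y$ on $H^3_b(Y;\mathbb R)$.

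The class $[\Omega]$ is invariant under isotopy, and additive when $\Omega$ is cut along spheres and tori. It is natural under maps that embed $\Omega$, and changes sign with the orientation. Maps do not increase the norm of such functionals.

We use the following results of Gromov \cite{G82}, in the form given in \cite[Theorems 1--3]{BBF}.
\begin{itemize}
\item The map $H^3_b(\Omega,\partial\Omega)\to H^3_b(\Omega)$ is an isometric isomorphism. By duality, $\|[\Omega]\|\le\|\Omega,\partial\Omega\|$, with equality when $[\Omega]$ is regarded as a functional on $H^3_b(\Omega)$.
\item For a finite graph of countable groups with amenable edge groups, any bounded classes on the vertex groups are the restrictions of a single bounded class, whose norm is the maximum of their norms.
\item Simplicial volume is additive along spheres and incompressible tori.
\end{itemize}
In particular $[\Omega]=0$ if $\Omega$ is a Seifert manifold with some open balls removed.

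A \emph{block} in $Y$ is a connected, $\pi_1$-injective toral domain $Q$ such that, after its boundary spheres are capped off, its interior has a complete hyperbolic metric of finite volume $\vol(Q)$. Then $v_3\|Q,\partial Q\|=\vol(Q)$.

\begin{lemma}\label{blocks}
For every toral domain $\Omega$ in $Y$ there are disjoint blocks $Q_j$ in $Y$ with $[\Omega]=\sum_j[Q_j]$.
\end{lemma}
\begin{proof}
Suppose that some torus of $\partial\Omega$ is not $\pi_1$-injective in $Y$. By the loop theorem, some torus $T\subset\partial\Omega$ has a compressing disk $D$ with $D\cap\partial\Omega=\partial D$. Let $Z$ be a regular neighborhood of $T\cup D$ on the side of $T$ that contains $D$. It is a solid torus with a ball removed, so $[Z]=0$. Add $Z$ to $\Omega$ or remove it from $\Omega$, according to the side. This replaces $T$ by a sphere and preserves $[\Omega]$.

After finitely many steps all boundary components are $\pi_1$-injective in $Y$, and hence so are all components of $\Omega$. By geometrization, $\Omega$ splits along spheres and incompressible tori into blocks and punctured Seifert pieces. The latter have class zero.
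\end{proof}

\begin{lemma}\label{atoms}
Let $X$ be closed, and let $\Hy(X)$ be the set of classes of blocks in $X$. Then:
\begin{enumerate}
\item $\Hy(X)$ is finite and linearly independent, and disjoint blocks have different classes;
\item $v_3\|[Q]\|=\vol(Q)$ for each block $Q$, and $[X]=\sum_{e\in\Hy(X)}e$;
\item the class of any toral domain is a sum of distinct elements of $\Hy(X)$, and its norm is the sum of their norms.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $X$ is connected. Any family of disjoint blocks can be completed, by decomposing its complement, to a decomposition of $X$ along spheres and incompressible tori into blocks $Q_1,\dots,Q_n$ and punctured Seifert pieces. Then $[X]=\sum[Q_i]$. The first two results quoted above give
\[
v_3\Big\|\sum t_i[Q_i]\Big\|=\sum|t_i|\vol(Q_i)\qquad(t_i\in\mathbb R).
\]

Let $Q_1',\dots,Q'_{n'}$ be the blocks of a second such decomposition. By uniqueness of the prime and JSJ decompositions, $n'=n$ and, after renumbering, $\pi_1Q_i'$ is conjugate to $\pi_1Q_i$ in $\pi_1X$. By Mostow--Prasad rigidity, this isomorphism is induced by a diffeomorphism of the capped pieces. Bounded cohomology depends only on the fundamental group, so $[Q_i']=\pm[Q_i]$. Both families are independent and sum to $[X]$, so all signs are positive.

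Thus $\Hy(X)=\{[Q_1],\dots,[Q_n]\}$. This proves (1) and (2), and (3) follows from Lemma \ref{blocks}.
\end{proof}

\subsection{A piece survives on one side}

Let a finite group $G$ act on a closed manifold $X$, not necessarily preserving orientation. Then $G$ acts on $\Hy(X)$ by $g\cdot[Q]=[gQ]$. For $S\subset\Hy(X)$ put $\vol(S)=v_3\sum_{e\in S}\|e\|$, and define
\[
V(X,G)=\frac1{|G|}\max\{\vol(S): S\text{ is a $G$-orbit in }\Hy(X)\}.
\]
We set $V(X,G)=0$ if $\Hy(X)$ is empty. By Lemma \ref{atoms},
\begin{equation}\label{Vbound}
V(X,G)\le v_3\|X\|/|G| .
\end{equation}

\begin{prop}\label{survive}
Let $U_1,U_2\subset X$ be invariant compact domains with smooth boundary. Suppose that some toral domain $\Omega$ satisfies $\Omega\subset\interior U_1$ and $X\setminus\interior\Omega\subset\interior U_2$. Then
\[
V(X,G)\le\max_{i=1,2}V(DU_i,G\times\Z/2).
\]
\end{prop}
\begin{proof}
Let $S$ be an orbit realizing $V(X,G)$, and let $e\in S$. Since $[X]=[\Omega]+[X\setminus\interior\Omega]$, the element $e$ occurs in one of the two summands. Let $U$ be the corresponding $U_i$. Apply Lemma \ref{blocks} with $Y=U$ and push forward to $X$. We obtain a block $Q$ in $U$ such that $e$ occurs in $[Q]_X$. Note that $Q$ need not be a block in $X$.

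The folding map is a retraction, so $Q$ is a block in $DU$. Let $S'=\{[gQ]_{DU}:g\in G\}$, let $\tau$ be the reflection of $DU$, and regard $\pi$ as a map $DU\to X$. Then
\[
\pi_*[gQ]_{DU}=[gQ]_X,\qquad\pi_*[\tau gQ]_{DU}=-[gQ]_X .
\]
By Lemma \ref{atoms}, $[gQ]_X$ is a sum of distinct elements of $\Hy(X)$, and $g\cdot e$ is one of them. The signs show that $S'$ and $\tau S'$ are disjoint. Also, every element of $S$ occurs in $\pi_*e'$ for some $e'\in S'$, so
\[
\vol(S')\ge v_3\sum_{e'\in S'}\|\pi_*e'\|\ge\vol(S).
\]
The $G\times\Z/2$-orbit $S'\cup\tau S'$ therefore has volume at least $2\vol(S)$.
\end{proof}

\section{Good balls and the proof of the collapsing theorem}\label{proof}

\subsection{A covering with summable overlaps}

\begin{lemma}\label{cover}
Let $M$ be $(\Lambda,\omega)$-collapsed with $\omega\le1$. There are points $x_1,\dots,x_n$ and radii $s_1\ge\dots\ge s_n>0$ such that:
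\begin{enumerate}
\item the balls $B(x_j,3s_j)$ cover $M$;
\item each ball $B(x_j,20s_j)$ satisfies \eqref{hyp};
\item for every $k$, we have $\sum_{j\le k}s_j^{-2}1_{B(x_j,5s_j)}\le11000\,s_k^{-2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $x$ and a radius $\rho$ as in \eqref{hyp}. Put $r_i=20^{-i}\rho$ and $q_i=r_i^{-3}\vol B(x,r_i)$. Then $q_0\le\omega\le1$, while $q_i$ tends to $4\pi/3$ or $2\pi/3$. So there is a first $i$ with $q_{i+1}\ge q_i$, and for it $q_i\le\omega$. With $s(x)=r_{i+1}$, the ball $B(x,20s(x))$ satisfies \eqref{hyp}, and
\begin{equation}\label{doubling}
\vol B(x,20s(x))\le8000\vol B(x,s(x)).
\end{equation}
Choose a finite subcover of $\{B(x,s(x))\}$. The Vitali lemma gives a disjoint subfamily $B(x_j,s_j)$ whose triples cover $M$. We order it by decreasing radius.

For (3), fix $y\in M$ and $s>0$. Let $J$ be the set of $j$ with $s_j\in[s,2s)$ and $y\in B(x_j,5s_j)$. Let $i\in J$ minimize $\vol B(x_i,s_i)$. The disjoint balls $B(x_j,s_j)$, $j\in J$, all lie in $B(x_i,17s_i)$. Hence $|J|\le8000$ by \eqref{doubling}. Now sum over $s=2^ms_k$ with $m\ge0$.
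\end{proof}

\subsection{Proof of Theorem \ref{B}}

We take $c\le1$, so that $\omega\le1$ and Lemma \ref{cover} applies. Choose continuous functions $0\le\chi_j\le1$ on $M$ that equal $1$ on the closed ball of radius $4s_j$ about $x_j$ and vanish outside $B(x_j,5s_j)$. For $0<\eta\le s_1^{-2}$ put
\[
F_k=R_-+\eta+C_1\sum_{j<k}s_j^{-2}\chi_j\qquad(1\le k\le n+1).
\]
For $k\le n$, Lemma \ref{cover}(3) gives $F_k+C_1s_k^{-2}\le R_-+C_2s_k^{-2}$ with $C_2$ universal. By Lemma \ref{cover}(2) and Minkowski's inequality, there is a universal $C$ such that
\begin{equation}\label{budget}
\int_{B(x_k,20s_k)}\Big(\frac{F_k+C_1s_k^{-2}}6\Big)^{3/2}\le\Lambda_*:=\big(\Lambda^{2/3}+C\omega^{2/3}\big)^{3/2}.
\end{equation}
Suppose, for a contradiction, that a hyperbolic piece $N$ of $M$ has $\vol(N)>\Lambda_*$. Fix $\eta$ so small that $(1+\eta)^{n+1}\le2$ and $(1+\eta)^{n+1}\Lambda_*<\vol(N)$.

For $k=1,\dots,n+1$ we construct a closed oriented Riemannian manifold $X_k$, an admissible action of $G_k=(\Z/2)^k$ on it, and an invariant Lipschitz map $p_k:X_k\to M$, such that:
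\begin{enumerate}
\item[(a)] $|dp_k|\le(1+\eta)^k$ and $(p_k)_*\vol_{X_k}\le(1+\eta)^k|G_k|\vol_M$;
\item[(b)] $p_k(X_k)$ misses $B(x_j,3s_j)$ for all $j<k$;
\item[(c)] $F_k\circ p_k$ is a potential for $X_k$;
\item[(d)] $V(X_k,G_k)\ge\vol(N)$.
\end{enumerate}
This will finish the proof, because $X_{n+1}$ is empty by (b) and non-empty by (d).

\smallskip\noindent\emph{The first step.} Since $H\ge0$, the function $F_1=R_-+\eta$ is a potential for $M$. Let $X_1=DM$ with the metric of Lemma \ref{double}, and let $p_1$ be the folding map. Then (a)--(c) hold. The piece $N$, with some balls removed, gives a block in $M$. This block and its mirror image are disjoint blocks in $DM$, which proves (d).

\smallskip\noindent\emph{The inductive step.} Suppose that $X_k$ has been constructed and $k\le n$. Write $s=s_k$ and $f=d(x_k,p_k(\cdot))$. Then $f$ is invariant and $|\nabla f|\le2$. We make three cuts.

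First apply Proposition \ref{bubble} to $-f$ and the interval $[-4s,-3s]$. We obtain an invariant domain $U_2$ with
\[
\{f\ge4s\}\subset\interior U_2,\qquad U_2\subset\{f>3s\},
\]
for which $F_{k+1}\circ p_k$ is a potential.

Next consider the band $\{5s<f<6s\}$. By (a), \eqref{budget} and Lemma \ref{cover}(2), the quantities in Proposition \ref{toral} satisfy
\[
\mu\le2\cdot6^{3/2}\Lambda_*\le C'(\Lambda+\omega),\qquad\theta\le16000\,\omega .
\]
So $(\mu+\theta)^2\theta\le c_1$ if $c$ is a small enough universal constant. We obtain a toral domain $\Omega$ with $\{f\le5s\}\subset\Omega\subset\{f<6s\}$.

Finally apply Proposition \ref{bubble} to $f$ and $[7s,8s]$. We obtain an invariant domain $U_1$ with
\[
\{f\le7s\}\subset\interior U_1,\qquad U_1\subset\{f<8s\},
\]
for which $F_k\circ p_k+C_1s^{-2}$ is a potential.

Give $DU_1$ and $DU_2$ the metrics of Lemma \ref{double}. By \eqref{Vbound}, Lemma \ref{volume}, (a) and \eqref{budget},
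\[
V(DU_1,G_{k+1})\le\frac{v_3\|DU_1\|}{2|G_k|}\le(1+\eta)^{k+1}\Lambda_*<\vol(N).
\]
The domains $U_1,U_2,\Omega$ satisfy the hypothesis of Proposition \ref{survive}. Together with (d), that proposition forces $V(DU_2,G_{k+1})\ge\vol(N)$. Thus $X_{k+1}=DU_2$ and $p_{k+1}=p_k\circ\pi$ satisfy (a)--(d).

This proves the volume bound. If $\Lambda<v_W$ and $\omega$ is small, then $\Lambda_*<v_W$, so $M$ has no hyperbolic piece. \qed

\subsection{Proofs of Theorem \ref{A} and Corollary \ref{D}}

Under the hypothesis of Theorem \ref{A} we have $\int_{B(x,\rho)}(R_-/6)^{3/2}\le\rho^{-3}\vol B(x,\rho)\le\omega_0$. So $M$ is $(\omega_0,\omega_0)$-collapsed. It is enough to choose $\omega_0$ with $4\omega_0^3\le c$ and $(1+C)^{3/2}\omega_0<v_W$.

For Corollary \ref{D}, let $v=\sup_x\vol B(x,r)$. Then $M$ is $(v,v/r^3)$-collapsed. Put $c'=(c/4)^{1/3}$. If $v\le c'\min\{r,r^3\}$, then $(v+v/r^3)^2v/r^3\le c$, and Theorem \ref{B} gives $\vol(N)\le v(1+Cr^{-2})^{3/2}$. \qed

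\section{Examples and sharpness}\label{sharp}

\begin{example}[The exponent]
Scale the distances in a closed hyperbolic manifold by $t\to0$, and take $\rho=1$. The volume tends to zero, and so does $\int R_-^p=O(t^{3-2p})$ for every $p<3/2$. Thus no smaller exponent gives a collapsing theorem.
\end{example}

\begin{example}[The restriction on $\Lambda^2\omega$]
Let $N_m$ be the $m$-fold cyclic cover of a closed hyperbolic manifold that fibers over the circle. The infinite cyclic cover has linear volume growth. So there is a constant $L$, independent of $m$, such that balls of radius $\rho\ge1$ in $N_m$ have volume at most $L\rho$. Hence $N_m$ is $(L\rho,L\rho^{-2})$-collapsed, with $(\Lambda+\omega)^2\omega\le4L^3$, while $\vol(N_m)\to\infty$. Therefore the constant $c$ in Theorem \ref{B} cannot be taken large, even when $\omega$ is arbitrarily small. The term $c'r$ in Corollary \ref{D} has the right order for the same reason.
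\end{example}

\begin{proof}[Proof of Theorem \ref{C}]
Let $N_1,\dots,N_q$ be the hyperbolic pieces, with largest volume $v_{\max}$ and total volume $v$. Theorem \ref{B} gives $\liminf_{\omega\to0}\Lambda_M(\omega)\ge v_{\max}$.

For the converse, fix $\varepsilon,\omega>0$ and choose $\rho$ with $v+1\le\omega\rho^3$. We construct a metric of volume at most $v+1$, together with regions $K_i$ that are isometric to subsets of the $N_i$. These regions will lie at mutual distance greater than $2\rho$, and the integral of $(R_-/6)^{3/2}$ outside them will be at most $\varepsilon$. A ball of radius $\rho$ meets at most one $K_i$, so this metric is $(v_{\max}+\varepsilon,\omega)$-collapsed.

Begin with a prime summand. Truncate the cusps of its hyperbolic pieces far out, and bend the ends into flat product collars. On its Seifert pieces, take metrics with flat product collars and shrink the fibers \cite{ChG}. Both operations keep the curvature bounded. They make the areas of the boundary tori, and the volume of the non-hyperbolic part, as small as we wish.

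To join two flat boundary tori with metrics $h_0$ and $h_1$, insert a cylinder $T^2\times I$ with metric $dt^2+h_t$, as follows. First contract $h_0$ exponentially to $\delta^2h_0$. This has universally bounded curvature and volume $O(\area h_0)$. Next pass to $\delta^2h_1$ by convex combinations in unit time, and keep this metric for time $3\rho$. Here the curvature is bounded independently of $\delta$, and the volume is $O(\delta^2)$. Finally expand exponentially to $h_1$. For small areas and small $\delta$, the cylinder contributes arbitrarily little to the volume and to $\int R_-^{3/2}$.

It remains to form the connected sum. The Gromov--Lawson construction \cite{GL,Ko} alters the metric only in arbitrarily small balls. It lowers $\min R$ by at most $1$, adds arbitrarily little volume, and ends in round cylinders of arbitrarily small radius. Prolong these cylinders to length $3\rho$. The resulting metric has the required properties.
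\end{proof}

\end{document}
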